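# Calibrated local stochastic volatility models exist

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global weak existence for the McKean–Vlasov equation that calibrates a local stochastic volatility model. The variance may be any progressively measurable process that is almost everywhere positive and has integrable paths. No bounds, moments, Markov property or restriction on correlation are needed. The target may be the family of marginals of any continuous martingale with absolutely continuous quadratic variation, and this condition is necessary. The proof rests on a compactness theorem: once the marginals are fixed, the leverage function cannot oscillate.

## 1. Introduction

### 1.1 The problem and previous results

Chaudru de Raynal and Frikha [6] proved well-posedness for elliptic McKean–Vlasov equations whose diffusion coefficient depends on the law without being Lipschitz for a Wasserstein distance. They require a bounded Hölder linear functional derivative. A central equation beyond the reach of such hypotheses is

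$$dS_t=S_t\,\sigma_{\rm Dup}(t,S_t)\sqrt{\frac{V_t}{\mathbb E[V_t\mid S_t]}}\;dW_t. \tag{1}$$

Here $V$ is a given stochastic variance and $\sigma_{\rm Dup}$ is Dupire's local volatility [8]. By Gyöngy's projection theorem [11], this is the equation that a local stochastic volatility model must solve to reproduce all call prices. The conditional expectation is discontinuous under weak convergence of laws, and it sits in the top-order coefficient.

Existence for (1) is a long-standing open problem [10, Chapter 11]. The best previous results are the following.

- Abergel and Tachet [1] solved the Fokker–Planck equation on a bounded domain, for short time, under a smallness assumption.
- Jourdain and Zhou [13] proved weak existence for a finite-state jump process $V$, under their Condition (C) on the spread of its values. This condition can fail with three values.
- Lacker, Shkolnikov and Zhang [15] constructed stationary solutions of a variant with confining drift, an independent diffusion factor, and $V$ bounded above and below. They wrote that the case of arbitrary adapted factors "seems completely out of reach".
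- Djete [7] allowed correlation, for variances $c+p(t,S_t)v(t,S_t,Y_t)$, where $c>0$ and $p$ is the density of the log-price. This choice regularizes the quotient.
- Mustapha [18] proved strong well-posedness for a similar regularization, with a time-constant finite-valued factor and smallness assumptions. Another regularization is treated in [3].

The general case is recorded as open in the recent paper [4]. We settle the existence question.

### 1.2 Results

Fix $T<\infty$. Let $\mathcal T$ be the space of $\varphi\in C^2(\mathbb R)$ such that $\varphi''$ has compact support.

A **Dupire flow** consists of a weakly continuous family $(\mu_t)_{t\le T}$ of probability measures on $\mathbb R$ with finite first moments, and a Borel function $a:[0,T]\times\mathbb R\to[0,\infty)$. With $M(dt,dx)=\mu_t(dx)\,dt$, we require that $a$ be $M$-integrable on bounded sets and that

$$\mu_t(\varphi)-\mu_0(\varphi)=\frac12\int_0^t\!\!\int a(s,x)\varphi''(x)\,\mu_s(dx)\,ds,\qquad\varphi\in\mathcal T. \tag{2}$$

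This is the weak form of Dupire's equation. In (1), $a=x^2\sigma_{\rm Dup}^2$. The function $a$ may be discontinuous, unbounded or degenerate, and the $\mu_t$ may have singular parts.

A **variance process** is a nonnegative progressively measurable process $V$ with

$$V_t>0\quad dt\otimes\mathbb P\text{-a.e.},\qquad\int_0^TV_t\,dt<\infty\quad\text{a.s.} \tag{3}$$

A **calibrated model** is a triple $(X,V,\lambda)$ on a filtered probability space carrying a Brownian motion $W$. Here $X$ is continuous and adapted, $V$ is a variance process, and $\lambda:[0,T]\times\mathbb R\to[0,\infty)$ is Borel. With $\alpha_t=\lambda(t,X_t)V_t$, we require:

- **(C1)** $\int_0^T\alpha_t\,dt<\infty$ a.s. and $dX_t=\sqrt{\alpha_t}\,dW_t$;
- **(C2)** $X_t$ has law $\mu_t$ for every $t$;
- **(C3)** $\mathbb E[\alpha_t\mid X_t]=a(t,X_t)$ for a.e. $t$.

We use jointly measurable versions of conditional expectations, obtained by conditioning on $(t,X_t)$ under $dt\otimes\mathbb P$. Put $m(t,x)=\mathbb E[V_t\mid X_t=x]\in(0,\infty]$. Then (C3) says that, $M$-a.e., $m<\infty$ on $\{a>0\}$ and $\lambda=a/m$. So a calibrated model solves (1) and has the prescribed marginals. We call $\lambda$ the (squared) leverage function.

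Let $\mathcal X=C([0,T];\mathbb R)$, with canonical process $X$. Given $(\Omega,\mathcal F,(\mathcal F_t),\mathbb P)$, equip $\Omega\times\mathcal X$ with $\bar{\mathcal F}_t=\mathcal F_t\otimes\sigma(X_s:s\le t)$. A **causal extension** is a probability $\bar{\mathbb P}$ on $\Omega\times\mathcal X$ with first marginal $\mathbb P$ such that

$$\bar{\mathbb E}[Z\,\Phi(X)]=\bar{\mathbb E}\big[\mathbb E[Z\mid\mathcal F_t]\,\Phi(X)\big]$$

for all $t$, all bounded $\mathcal F$-measurable $Z$, and all bounded continuous $\Phi$ depending only on the path up to time $t$. Every $(\mathcal F_t)$-martingale remains a martingale on such an extension. In particular the joint dynamics of $(V,W)$ are unchanged.

**Theorem 1.** *Let $(\mu,a)$ be a Dupire flow. Let $(\Omega,\mathcal F,(\mathcal F_t),\mathbb P)$ carry an $(\mathcal F_t)$-Brownian motion $W$ and an $\mathcal F_0$-measurable variable $\xi$ with law $\mu_0$.*

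*(a) For every variance process $V$, there are a function $\lambda$ and a causal extension on which $(X,V,\lambda)$ is a calibrated model driven by $W$, with $X_0=\xi$. The process $X$ is a true martingale.*

*(b) The same holds if $V=V_t(\omega,X)$ is $(\bar{\mathcal F}_t)$-progressive and satisfies two conditions:*

- *for each $\omega$, the map $X\mapsto V(\omega,X)$ is continuous from $\mathcal X$ to $L^1(0,T)$;*
- *for each $R$, there are measurable processes $V_R^\pm$ on $\Omega$ satisfying (3) such that $V_R^-\le V(\cdot,X)\le V_R^+$ whenever $\|X\|_\infty\le R$.*

*Conversely, the marginals of any continuous martingale with absolutely continuous quadratic variation form a Dupire flow, for some $a$.*

Thus any one variance process can be calibrated to every call surface that some Itô martingale produces. Part (a) covers the Heston model with or without the Feller condition, and the SABR, multifactor Bergomi and rough Bergomi variances. It allows deterministic initial data, any volatility of volatility, and any correlation in $[-1,1]$.

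Part (b) covers variances $v(t,X_t,Y_t)$ with $v$ continuous and positive and $Y$ càdlàg and adapted. It also covers path-dependent volatility [9] given by continuous positive functions of running maxima or moving averages. It does not cover the spot-dependent jump rates allowed in [13].

The main step is the following compactness theorem.

**Theorem 2.** *Let $(X^n,V^n,\lambda_n)$ be calibrated models for the same Dupire flow, possibly on different spaces. Suppose that*

$$\int_0^T\big(V^n_t\mathbf 1_{\{V^n_t>N\}}+\mathbf 1_{\{V^n_t<1/N\}}\big)\,dt\xrightarrow[N\to\infty]{}0\quad\text{in probability, uniformly in }n. \tag{4}$$

*(a) For each $R$, the processes $\alpha^n\mathbf 1_{\{|X^n|\le R\}}$ are uniformly integrable under $dt\otimes\mathbb P$. The laws of $X^n$ are tight in $\mathcal X$.*

*(b) If the laws of $V^n$ are also tight in $L^1(0,T)$, then a subsequence of $\lambda_n$ converges in $M$-measure to a finite function.*

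We prove weak existence only. In this generality both uniqueness and strong existence fail (Section 8). We do not settle them for smooth nondegenerate data.

### 1.3 Method and tools

Let $\pi$ be the conditional law of $V_t$ given $X_t=x$, and let $\theta(dv)=v\,\pi(dv)/m$ be its size-biased version. Then $\pi$ describes how mass is shared among variance levels, and $\theta$ describes how diffusive flux is shared. We show that $\pi\otimes\theta+\theta\otimes\pi$ passes to weak limits. Testing it against the kernel $1/(v+w)$ then forces strong convergence.

The general strategy is the compensated compactness of Murat and Tartar [17, 19]. The bilinear form of Section 3 is a mixed parabolic Monge–Ampère measure, in the spirit of Krylov [14]. Its identification parallels Müller's "Det = det" theorem [16]. Size-biasing was used for the stationary problem in [15].

Besides textbook material, we use two results.

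**Superposition principle** [5, Theorem 1.1]. Let $(\nu_t)$ be a weakly continuous family of probability measures on $\mathbb R$ solving $\partial_t\nu=\frac12\partial_{xx}(b\nu)$. Suppose $b\ge0$ is Borel and $\iint b\,(1+x^2)^{-1}d\nu_t\,dt<\infty$. Then $dY=\sqrt{b(t,Y)}\,dB$ has a weak solution with marginals $\nu_t$.

**Compactness for stable convergence** [12]. Let $\mathbb P_n$ be probability measures on $\Omega\times\mathcal Y$, with $\mathcal Y$ Polish, having a common first marginal and tight second marginals. Then a subsequence converges stably to a probability measure. This means that the integrals of all bounded measurable functions that are continuous in the second variable converge.

## 2. Dupire flows

Write $z=(t,x)$, and let $dz$ be Lebesgue measure. For a Radon measure $\nu$, let $\nu^{ac}$ be the density of its absolutely continuous part. Define the call surface
$$C(t,x)=\int(y-x)^+\mu_t(dy).$$

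**Lemma 3.** *The function $C$ is continuous, and $\partial_{xx}C=M$ and $\partial_tC=\frac12aM$ as distributions. Moreover $\int a\,(1+x^2)^{-1}dM<\infty$, and $aM$ is absolutely continuous.*

*Proof.* The function $C$ is convex and 1-Lipschitz in $x$, with $\partial_{xx}C=M$. Apply (2) to $\varphi(y)=\int(y-x)^+\psi(x)\,dx$, where $\psi\in C_c(\mathbb R)$. This gives
$$\int\big(C(t,x)-C(0,x)\big)\psi(x)\,dx=\frac12\int_0^t\mu_s(a\psi)\,ds.$$
Continuity of $C$ and the formula for $\partial_tC$ follow. Since $C(T,\cdot)-C(0,\cdot)$ is bounded, letting $\psi\uparrow(1+x^2)^{-1}$ gives the integrability.

Let the subscript $\varepsilon$ denote convolution in $(t,x)$ with a nonnegative mollifier. By Cauchy–Schwarz,
$$\big((\sqrt a\,M)_\varepsilon\big)^2\le M_\varepsilon\,(aM)_\varepsilon=2\,\partial_{xx}C_\varepsilon\,\partial_tC_\varepsilon=\partial_x\big(2\,\partial_xC_\varepsilon\,\partial_tC_\varepsilon\big)-\partial_t\big((\partial_xC_\varepsilon)^2\big).$$
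We have $|\partial_xC_\varepsilon|\le1$, and $\partial_tC_\varepsilon$ is bounded in $L^1_{loc}$. Testing against cutoff functions shows that $(\sqrt aM)_\varepsilon$ is bounded in $L^2_{loc}((0,T)\times\mathbb R)$. So $\sqrt aM$, and hence $aM$, is absolutely continuous. ∎

Choose a finite Borel version $\rho$ of $M^{ac}$ that vanishes on a null set carrying the singular part of $M$. By Lemma 3, $a=0$ $M$-a.e. on $\{\rho=0\}$, and we redefine $a$ to be zero there. Set
$$j=\partial_tC=\tfrac12a\rho,\qquad G=\{a>0\}=\{j>0\}.$$
On $G$ we have $M=\rho\,dz$.

Call a bounded Borel set $E\subset G$ **good** if $\rho$ and $j$ are bounded above and away from zero on $E$. The set $G$ is a countable union of good sets.

**Lemma 4.** *In a calibrated model, $\varphi(X_t)-\frac12\int_0^t\varphi''(X_s)\alpha_s\,ds$ is a martingale for every $\varphi\in\mathcal T$. In particular, $X$ is a martingale.*

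*Proof.* Nonnegative functions span $\mathcal T$, so assume $\varphi\ge0$. The process is a local martingale bounded below by $-\frac12\int_0^T|\varphi''(X_s)|\alpha_s\,ds$, which is integrable by (C2) and (C3). It is therefore a supermartingale. Its expectation is constant by (2). ∎

*Proof of the converse in Theorem 1.* Let $Y$ be a continuous martingale with $d\langle Y\rangle=\beta_t\,dt$, and let $\varphi\in\mathcal T$ be convex. Apply Itô's formula up to localizing times. The stopped values of $Y$ are uniformly integrable and $\varphi$ has linear growth. With monotone convergence this gives
$$\mathbb E\varphi(Y_t)-\mathbb E\varphi(Y_0)=\tfrac12\,\mathbb E\int_0^t\varphi''(Y_s)\beta_s\,ds.$$
Convex functions span $\mathcal T$. So $a(t,x)=\mathbb E[\beta_t\mid Y_t=x]$ is $M$-integrable on bounded sets and satisfies (2). ∎

## 3. A weakly continuous bilinear form

Let $Q=(s,s')\times\mathbb R$. Let $\mathcal K$ be the cone of continuous functions $U$ on $Q$ that are convex in $x$ and whose distributional derivative $u=\partial_tU$ is a nonnegative locally integrable function.

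For $U\in\mathcal K$, the function $F=\partial_xU$ is locally bounded, and $\partial_{xx}U$ is a nonnegative Radon measure. Put $p=(\partial_{xx}U)^{ac}$. For a second element $\tilde U\in\mathcal K$, with corresponding $\tilde u,\tilde F,\tilde p$, define the distribution

$$D(U,\tilde U)=\partial_x\big(F\tilde u+\tilde Fu\big)-\partial_t\big(F\tilde F\big). \tag{5}$$

This expression is bilinear. It is unchanged when an affine function of $x$ is added to $U$ or $\tilde U$. For smooth functions it equals $p\tilde u+\tilde pu$.

**Lemma 5.**

*(a) Suppose that $U_n\to U$ and $\tilde U_n\to\tilde U$ locally uniformly, all in $\mathcal K$, and that $u_n,\tilde u_n$ are locally uniformly integrable. Then $D(U_n,\tilde U_n)\to D(U,\tilde U)$ as distributions.*

*(b) $D(U,\tilde U)$ is a nonnegative Radon measure.*

*(c) $D(U,\tilde U)^{ac}=p\tilde u+\tilde pu$ a.e.*

*Proof.* (a) By convexity, $F_n\to F$ and $\tilde F_n\to\tilde F$ almost everywhere and locally boundedly. Also $u_n\rightharpoonup u$ and $\tilde u_n\rightharpoonup\tilde u$ weakly in $L^1_{loc}$. By Egorov's theorem and uniform integrability, each product in (5) converges weakly in $L^1_{loc}$.

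(b) Mollify and apply (a) on smaller strips. A nonnegative distribution is a Radon measure.

(c) For $z_0=(t_0,x_0)$ and a Radon measure $\nu$, put
$$\nu^r(B)=r^{-3}\,\nu\{(t_0+r^2\tau,\,x_0+ry):(\tau,y)\in B\}.$$
By Lebesgue's differentiation theorem for the parabolic metric, for a.e. $z_0$ we have $\nu^r\to\nu^{ac}(z_0)\,d\tau\,dy$ in total variation on compact sets as $r\downarrow0$. Fix $z_0$ at which this holds for $\partial_{xx}U$, $\partial_{xx}\tilde U$, $u\,dz$, $\tilde u\,dz$ and $D(U,\tilde U)$. Define
$$U^r(\tau,y)=r^{-2}U(t_0+r^2\tau,x_0+ry)-l_r(y).$$
Choose the affine function $l_r$ so that the convex function $\bar U^r(y)=\frac12\int_{-1}^1U^r(\tau,y)\,d\tau$ attains the minimum value $0$ at $y=0$.

The second derivative of $\bar U^r$ converges to $p(z_0)\,dy$ locally in total variation. Hence $\bar U^r\to p(z_0)y^2/2$ locally uniformly. Also $\partial_\tau U^r\to u(z_0)$ in $L^1_{loc}$. Hence $U^r(\tau,\cdot)-\bar U^r\to u(z_0)\tau$ in $L^1_{loc}(\mathbb R)$, uniformly for bounded $\tau$.

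For convex functions, convergence in $L^1_{loc}$ implies locally uniform convergence. Applying this along arbitrary sequences $\tau_r\to\tau$ gives
$$U^r(\tau,y)\to\tfrac12p(z_0)y^2+u(z_0)\tau\quad\text{locally uniformly.}$$
The same argument applies to $\tilde U$. By (a),
$$D(U,\tilde U)^r=D(U^r,\tilde U^r)\to(p\tilde u+\tilde pu)(z_0)\,d\tau\,dy.$$
The left side also converges to $D(U,\tilde U)^{ac}(z_0)\,d\tau\,dy$. ∎

Absolutely continuous parts do not in general pass to vague limits. They do under the following domination.

**Lemma 6.** *Let $0\le\nu_n\le\Lambda_n$ be Radon measures on $Q$ converging vaguely to $\nu$ and $\Lambda$. Suppose $\Lambda_n^{ac}\to\Lambda^{ac}$ a.e. Let $E\subset Q$ be a bounded Borel set on which the $\Lambda_n^{ac}$ are uniformly bounded. Then $\nu_n^{ac}\rightharpoonup\nu^{ac}$ weak-star in $L^\infty(E)$.*

*Proof.* Let $h$ be a weak-star limit point. Testing against nonnegative functions in $C_c(Q)$ gives $h\mathbf 1_E\,dz\le\nu$, so $h\le\nu^{ac}$ on $E$. The same argument for $\Lambda_n-\nu_n$ gives $\Lambda^{ac}-h\le\Lambda^{ac}-\nu^{ac}$ on $E$. Hence $h=\nu^{ac}$. ∎

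## 4. Rigidity of size-biasing

**Lemma 7.** *Let $E\subset\mathbb R^2$ have finite measure. Let $\pi_n$ be probability kernels from $E$ to $(0,\infty)$ with finite means $m_n$, and put $\theta_n(dv)=v\,\pi_n(dv)/m_n$. Let $\pi,\theta$ be probability kernels from $E$ to $(0,\infty)$. Suppose that for all $\varphi,\psi\in C_c(0,\infty)$, weak-star in $L^\infty(E)$, we have $\pi_n(\varphi)\rightharpoonup\pi(\varphi)$, $\theta_n(\varphi)\rightharpoonup\theta(\varphi)$ and*

$$\pi_n(\varphi)\theta_n(\psi)+\theta_n(\varphi)\pi_n(\psi)\rightharpoonup\pi(\varphi)\theta(\psi)+\theta(\varphi)\pi(\psi). \tag{6}$$

*Then a.e. on $E$ the mean $m$ of $\pi$ is finite and $\theta(dv)=v\,\pi(dv)/m$. Moreover $m_n\to m$ in measure.*

*Proof.* Put $\Gamma=\pi\otimes\theta+\theta\otimes\pi$ and

$$\Gamma_n=\pi_n\otimes\theta_n+\theta_n\otimes\pi_n=\frac{v+w}{m_n}\,\pi_n(dv)\,\pi_n(dw). \tag{7}$$

For Borel $B\subset E$, (6) shows that $\int_B\Gamma_n\,dz\to\int_B\Gamma\,dz$ vaguely on $(0,\infty)^2$. All these measures have mass $2|B|$. Hence $\Gamma_n(k)\rightharpoonup\Gamma(k)$ weak-star for every bounded continuous $k$ on $(0,\infty)^2$.

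*Step 1: identification of $\theta$.* Take $k(v,w)=\varphi(v)\,w/(v+w)$. By (7), $\Gamma_n(k)=\pi_n(\varphi)$. Therefore $\Gamma(k)=\pi(\varphi)$ a.e. Using countably many $\varphi$ and rearranging, we obtain for a.e. $z$ the identity of measures

$$\pi(dv)\int\frac{v}{v+w}\,\theta(dw)=\theta(dv)\int\frac{w}{v+w}\,\pi(dw). \tag{8}$$

Fix such a $z$. Both integrals in (8) are positive and finite. So $\theta(dv)=\ell(v)\,v\,\pi(dv)$ for a positive finite function $\ell$. Consider the symmetric measure
$$\kappa(dv,dw)=\frac{vw}{v+w}\,\pi(dv)\,\pi(dw).$$
It may be infinite, but
$$\int\ell(v)\,d\kappa=\iint\frac{w}{v+w}\,\theta(dv)\,\pi(dw)\le1.$$
Integrate (8) against the bounded function $\chi=\arctan\ell$. This gives $\int\chi(v)\ell(w)\,d\kappa=\int\chi(v)\ell(v)\,d\kappa$. By symmetry,
$$\int\big(\chi(v)-\chi(w)\big)\big(\ell(v)-\ell(w)\big)\,d\kappa=0.$$
The integrand is nonnegative and vanishes only where $\ell(v)=\ell(w)$. Since $\kappa$ is equivalent to $\pi\otimes\pi$, the function $\ell$ is constant $\pi$-a.e. Since $\theta$ has mass one, $m<\infty$ and $\ell=1/m$.

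*Step 2: strong convergence.* We now know that $\Gamma=(v+w)\,\pi\otimes\pi/m$. Taking $k(v,w)=\varphi(v)\psi(w)/(v+w)$ gives
$$\frac{\pi_n(\varphi)\pi_n(\psi)}{m_n}\rightharpoonup\frac{\pi(\varphi)\pi(\psi)}{m},\qquad\varphi,\psi\in C_c(0,\infty).$$
Expanding the square, we find
$$\frac{\big(\pi_n(\varphi)\pi(\psi)-\pi_n(\psi)\pi(\varphi)\big)^2}{m_n}\rightharpoonup0.$$
These functions are nonnegative, so they converge to zero in $L^1(E)$.

Choose $\psi_R\in C_c(0,\infty)$ with $0\le\psi_R\uparrow1$. Since $\pi$ and $\theta$ are probability kernels,

$$\lim_{R\to\infty}\lim_{n\to\infty}\int_E\big(2-\pi_n(\psi_R)-\theta_n(\psi_R)\big)\,dz=0. \tag{9}$$

Where $\theta_n(\psi_R)\ge\frac12$, we have $m_n\le2\sup_v v\psi_R(v)$. So $m_n$ is bounded in measure. Consequently
$$\pi_n(\varphi)\pi(\psi_R)-\pi_n(\psi_R)\pi(\varphi)\to0\quad\text{in measure.}$$
By (9), $\pi_n(\varphi)\to\pi(\varphi)$ in measure for every $\varphi\in C_c(0,\infty)$. In particular,
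$$m_n\,\theta_n(\psi_R)=\pi_n(v\psi_R)\to\pi(v\psi_R)\quad\text{in measure.}$$
As $R\to\infty$, $\pi(v\psi_R)\uparrow m<\infty$. Together with (9), this gives $m_n\to m$ in measure. ∎

## 5. Simple variance processes

We first solve the Fokker–Planck system for finitely many constant variances, with no condition on their values.

**Proposition 8.** *Let $v_1,\dots,v_d>0$ be distinct, and let $\mu_0=\sum_i\nu^i$ with $\nu^i\ge0$. There are a Borel function $\lambda\ge0$ and weakly continuous families of nonnegative measures $\mu_t^i$, each of constant mass, such that*
$$\mu^i_0=\nu^i,\qquad\sum_i\mu^i_t=\mu_t,\qquad\partial_t\mu^i=\tfrac12v_i\,\partial_{xx}(\lambda\mu^i),$$
*and $\lambda\sum_iv_i\mu^i_t=a\mu_t$ for a.e. $t$.*

*Proof.*

*Step 1: an exactly calibrated lattice system.* Let $\delta=1/n$ and $I_k=[k\delta,(k+1)\delta)$ for $|k|\le n^2+1$. Write $\Delta h_k=\delta^{-2}(h_{k+1}-2h_k+h_{k-1})$.

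Let $c_k(t)$ and $j_k(t)$ be the averages over $I_k$ of $C(t,x)+\delta x^2/2$ and of $j(t,x)$. Then $c_k$ is absolutely continuous, $c_k'=j_k$, and $\Delta c_k\ge\delta$.

Let $U^i_k(0)$ be the average over $I_k$ of $\int(y-x)^+\nu^i(dy)+\delta x^2/(2d)$. Consider the system

$$\frac{d}{dt}U_k^i=j_k\,\frac{v_i(\Delta U^i_k)^+}{\sum_lv_l(\Delta U^l_k)^+}\quad(|k|\le n^2),\qquad\frac d{dt}U^i_k=\frac{j_k}{d}\quad(|k|=n^2+1). \tag{10}$$

It preserves the constraint $\sum_iU^i_k=c_k$. On that constraint, the denominators are at least $\delta\min_lv_l$. In the variables $U^i_k-c_k/d$, it is therefore an ODE on a linear subspace, with a global Lipschitz constant that is integrable in time. So it has a solution on $[0,T]$.

Put $p^i_k=\Delta U^i_k$ and $u^i_k=\frac d{dt}U^i_k\ge0$. Initially $p^i_k\ge0$. Whenever $p^i_k\le0$ we have $u^i_k=0$, and thus $\frac d{dt}p^i_k=\delta^{-2}(u^i_{k+1}+u^i_{k-1})\ge0$. Hence $p^i_k\ge0$ at all times. Also,

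$$0\le U^i_k(t)-U^i_k(s)\le c_k(t)-c_k(s),\qquad s\le t. \tag{11}$$

*Step 2: limits.* From now on, $U^i_n,p^i_n,u^i_n$ denote the step functions of $x$ taking these values on the cells of mesh $1/n$. Their domains exhaust $[0,T]\times\mathbb R$. Put $\rho_n=\sum_ip^i_n$ and $j_n=\sum_iu^i_n$.

The function $j_n$ is the cell average of $j$, so $j_n\to j$ a.e. and in $L^1_{loc}$. The quantity $\rho_n(t,x)-\delta$ is the integral against $\mu_t$ of a probability density that is bounded by $1/\delta$ and supported within $2\delta$ of $x$. For a.e. $t$, $\rho(t,\cdot)=\mu_t^{ac}$. So Lebesgue's differentiation theorem gives $\rho_n\to\rho$ a.e.

By (11) and discrete convexity, the piecewise linear interpolants of $U^i_n$ are locally bounded and equicontinuous. Along a subsequence, $U^i_n\to U^i$ locally uniformly on $[0,T]\times\mathbb R$. The limits are continuous and convex in $x$, and $\sum_iU^i=C$.

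Since $0\le u^i_n\le j_n$, we have $U^i\in\mathcal K$ and $u^i_n\rightharpoonup u^i=\partial_tU^i$ weakly in $L^1_{loc}$. Also $p^i_n\,dz\to\partial_{xx}U^i$ vaguely. Put $p^i=(\partial_{xx}U^i)^{ac}$, with versions such that $\sum_ip^i=\rho$.

Let $\nabla^\pm h(x)=\pm(h(x\pm\delta)-h(x))/\delta$. By convexity, $\nabla^\pm U^i_n\to\partial_xU^i$ almost everywhere and locally boundedly. For $\chi\in C_c^\infty((0,T)\times\mathbb R)$ and large $n$, integration by parts in $t$ and summation by parts in $x$ give
$$\int\chi\,(p^i_nu^l_n+p^l_nu^i_n)=\int\partial_t\chi\;\nabla^+U^i_n\,\nabla^+U^l_n-\int\nabla^-\chi\;\big(u^l_n\nabla^-U^i_n+u^i_n\nabla^-U^l_n\big).$$
Passing to the limit as in Lemma 5(a), we obtain
$$(p^i_nu^l_n+p^l_nu^i_n)\,dz\to D(U^i,U^l)\quad\text{vaguely.}$$
Summing over $i,l$ gives $2\rho_nj_n\,dz\to D(C,C)$. By Lemma 5(c), $D(C,C)^{ac}=2\rho j$, which is the a.e. limit of $2\rho_nj_n$.

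*Step 3: identification.* By Egorov's theorem, $G$ is covered up to a null set by countably many good sets $E$ on which $\rho_n\to\rho$ and $j_n\to j$ uniformly. On such a set, apply Lemma 6 with $\Lambda_n=\rho_n\,dz$ and with $\Lambda_n=2\rho_nj_n\,dz$. Together with Lemma 5(c), this gives, weak-star in $L^\infty(E)$,
$$p^i_n\rightharpoonup p^i,\qquad u^i_n\rightharpoonup u^i,\qquad p^i_nu^l_n+p^l_nu^i_n\rightharpoonup p^iu^l+p^lu^i.$$
By (10), the kernel $\theta_n=\sum_i(u^i_n/j_n)\delta_{v_i}$ is the size-biased version of $\pi_n=\sum_i(p^i_n/\rho_n)\delta_{v_i}$. Lemma 7 applies and yields
$$u^i=j\,\frac{v_ip^i}{\sum_lv_lp^l}\quad\text{a.e. on }G.$$
Off $G$, $u^i=0$ a.e.

Set $\lambda=2j/\sum_lv_lp^l$ on $G$ and $\lambda=0$ elsewhere, and put $\mu^i_t=\partial_{xx}U^i(t,\cdot)$. The singular part of $\partial_{xx}U^i\le M$ does not charge $G$. Hence
$$\partial_tU^i=\tfrac12v_i\lambda\,\partial_{xx}U^i$$
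as measures. Differentiating twice in $x$ gives the equation for $\mu^i$. Summing over $i$ gives $\lambda\sum_iv_i\mu_t^i=a\mu_t$.

Finally, $U^i(t,\cdot)-U^i(0,\cdot)$ is bounded by (11), so the mass of $\mu_t^i$ is constant. Continuity of $U^i$ then gives weak continuity of $\mu^i$. ∎

Call $V$ **simple** if there is a partition $0=t_0<\dots<t_q=T$ such that, on each $(t_k,t_{k+1}]$, $V$ equals an $\bar{\mathcal F}_{t_k}$-measurable variable $V_{(k)}$ with finitely many values in $(0,\infty)$.

**Proposition 9.** *The conclusion of Theorem 1(a) holds for every simple $V$.*

*Proof.* We use the gluing construction of Yamada and Watanabe [20]. Set $X_0=\xi$. Suppose that a causal calibrated model has been constructed up to time $t_k$.

Let $v_i$ be the values that $V_{(k)}$ takes with positive probability. Apply Proposition 8 on $[t_k,t_{k+1}]$ with
$$\nu^i=\bar{\mathbb P}(V_{(k)}=v_i,\ X_{t_k}\in\cdot\,).$$
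Since $v_i\lambda\mu^i_t\le a\mu_t$, Lemma 3 allows us to use the superposition principle. For each $i$ we get a weak solution $(Y,B)$ of $dY=\sqrt{v_i\lambda(t,Y)}\,dB$ on $[t_k,t_{k+1}]$, with $B_{t_k}=0$ and marginals $\mu_t^i/\nu^i(\mathbb R)$.

Let $R_i(y,w;\cdot)$ be the conditional law of $Y$ given $(Y_{t_k},B)=(y,w)$. The increments of $B$ after time $t$ are independent of $(Y,B)$ up to time $t$. So the restriction of $R_i$ to paths up to time $t$ depends a.s. only on $y$ and $w|_{[t_k,t]}$.

Given $\omega$ and $X|_{[0,t_k]}$, continue $X$ on the event $\{V_{(k)}=v_i\}$ by sampling from $R_i(X_{t_k},W-W_{t_k};\cdot)$. By the preceding paragraph, the extension remains causal.

The process $W-W_{t_k}$ is independent of $\bar{\mathcal F}_{t_k}$. Hence, conditionally on $V_{(k)}=v_i$, the pair $(X,W-W_{t_k})$ on $[t_k,t_{k+1}]$ has the law of $(Y,B)$. This gives (C1). It also gives $\bar{\mathbb P}(V_{(k)}=v_i,X_t\in\cdot\,)=\mu^i_t$, so (C2) and (C3) follow from Proposition 8. ∎

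## 6. Proof of Theorem 2

Write $m_n(t,x)=\mathbb E[V^n_t\mid X^n_t=x]$.

### Part (a)

Fix $R$. For $K>0$, let $\tau_n=T\wedge\inf\{t:\int_0^tV^n_s\,ds\ge K\}$. Then
$$\alpha^n_t\mathbf 1_{\{|X_t^n|\le R\}}\le\alpha^n_t\mathbf 1_{\{|X^n_t|\le R,\ t>\tau_n\}}+\alpha^n_t\mathbf 1_{\{|X^n_t|\le R,\ \lambda_n(t,X^n_t)>K\}}+KV^n_t\mathbf 1_{\{t\le\tau_n\}}.$$
We show that the first two terms are small in $L^1$ for large $K$, uniformly in $n$, and that the third is uniformly integrable for fixed $K$.

*First term.* Choose a convex $\varphi\in\mathcal T$ with $\varphi\ge0$ and $\varphi''\ge1$ on $[-R,R]$. By Lemma 4, the integral of the first term is at most
$$2\,\mathbb E[\varphi(X^n_T)-\varphi(X^n_{\tau_n})]\le2\,\mathbb E[\varphi(X^n_T);\,\tau_n<T].$$
This tends to zero uniformly in $n$ as $K\to\infty$. Indeed $X^n_T$ has the fixed law $\mu_T$, and $\sup_n\mathbb P(\tau_n<T)\to0$ by (4).

*Second term.* By (C3), its integral equals $\int_{\{|x|\le R,\ \lambda_n>K\}}a\,dM$. The conditional Markov inequality gives
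$$M(m_n\le\varepsilon)\le2\,\mathbb E\int_0^T\mathbf 1_{\{V^n_t\le2\varepsilon\}}\,dt.$$
Since $\lambda_n=a/m_n$, (4) implies $\sup_nM(\lambda_n>K)\to0$. So this integral also tends to zero uniformly.

*Third term.* By (4), as $N\to\infty$,
$$\mathbb E\int_0^{\tau_n}V^n_t\mathbf 1_{\{V^n_t>N\}}\,dt\le\mathbb E\Big[K\wedge\int_0^TV^n_t\mathbf 1_{\{V^n_t>N\}}\,dt\Big]\to0$$
uniformly in $n$. This proves the uniform integrability.

Doob's inequality gives

$$\mathbb P(\|X^n\|_\infty>R)\le\mu_T(|x|)/R. \tag{12}$$

On $\{\|X^n\|_\infty\le R\}$ we have, for every $N$,
$$\langle X^n\rangle_t-\langle X^n\rangle_s\le N(t-s)+\int_0^T\alpha^n_r\mathbf 1_{\{\alpha^n_r>N,\ |X^n_r|\le R\}}\,dr.$$
So the brackets are tight in $\mathcal X$. By the Dambis–Dubins–Schwarz theorem, so are the $X^n$.

### Part (b)

Fix a good set $E\subset[0,T]\times[-R,R]$. It suffices to find a subsequence along which $m_n$ converges in measure on $E$ to a limit in $(0,\infty)$. A diagonal argument then finishes the proof, because $\lambda_n=a/m_n$ on $G$ and $\lambda_n=0$ $M$-a.e. off $G$.

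*Step 1: limiting kernels.* For a bounded measurable process $H$, define
$$f_n[H]=\mathbb E[H_t\mid X^n_t=x],\qquad g_n[H]=\mathbf 1_G\,\frac{\mathbb E[H_t\alpha^n_t\mid X^n_t=x]}{a(t,x)}.$$
If $0\le H\le1$, both take values in $[0,1]$. Since $E$ is good,

$$\int_E\big(|f_n[H]|+|g_n[H]|\big)\,dz\le c_E\,\mathbb E\int_0^T|H_t|\big(1+\alpha^n_t\mathbf 1_{\{|X^n_t|\le R\}}\big)\,dt. \tag{13}$$

By part (a), for $|H|\le1$ the right side is small whenever $\mathbb E\int|H_t|\,dt$ is small, uniformly in $n$.

Let $\pi_n$ be the conditional law of $V^n_t$ given $X^n_t=x$, and let $\theta_n$ be its size-biased version. On $E$,
$$\pi_n(\varphi)=f_n[\varphi(V^n)],\qquad\theta_n(\varphi)=g_n[\varphi(V^n)].$$
Apply (13) to $H=\mathbf 1_{\{V^n\notin[1/N,N]\}}$ and use (4). The measures $\int_E\pi_n\,dz$ and $\int_E\theta_n\,dz$ are then tight on $(0,\infty)$. By compactness for stable convergence, along a subsequence $\pi_n(\varphi)\rightharpoonup\pi(\varphi)$ and $\theta_n(\varphi)\rightharpoonup\theta(\varphi)$ for all $\varphi\in C_c(0,\infty)$, where $\pi,\theta$ are probability kernels.

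By Lemma 7, it remains to verify (6). We may assume $0\le\varphi,\psi\le1$.

*Step 2: freezing the labels.* For an integer $q$, put $t_k=kT/q$. For $y\in L^1(0,T)$, let $A_qy$ be zero on $[0,t_1]$. On $(t_k,t_{k+1}]$ with $k\ge1$, let it be the average of $y$ over $(t_{k-1},t_k)$. The operators $A_q$ are contractions of $L^1$ converging strongly to the identity. The convergence is therefore uniform on compact sets.

Put $H^n=A_q\varphi(V^n)$ and $\tilde H^n=A_q\psi(V^n)$. The laws of $\varphi(V^n)$ and $\psi(V^n)$ are tight in $L^1$, so
$$\lim_{q\to\infty}\sup_n\mathbb E\int_0^T\big(|H^n_t-\varphi(V^n_t)|+|\tilde H^n_t-\psi(V^n_t)|\big)\,dt=0.$$
Abbreviate $f_n=f_n[H^n]$, $g_n=g_n[H^n]$, $\tilde f_n=f_n[\tilde H^n]$ and $\tilde g_n=g_n[\tilde H^n]$. By (13), these approximate $\pi_n(\varphi),\theta_n(\varphi),\pi_n(\psi),\theta_n(\psi)$ in $L^1(E)$ as $q\to\infty$, uniformly in $n$. All these functions lie in $[0,1]$, and $L^1$ bounds pass to weak-star limits.

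So (6) follows from this claim. For fixed $q$, along any subsequence on which $f_n,g_n,\tilde f_n,\tilde g_n$ have weak-star limits $f,g,\tilde f,\tilde g$ in $L^\infty(E)$,

$$f_n\tilde g_n+\tilde f_ng_n\rightharpoonup f\tilde g+\tilde fg. \tag{14}$$

*Step 3: proof of (14).* Work on one strip $Q=(t_k,t_{k+1})\times\mathbb R$. There, $H^n$ equals an $\mathcal F_{t_k}$-measurable variable $Z_n\in[0,1]$. Define
$$U_n(t,x)=\mathbb E\big[Z_n(X^n_t-x)^+\big].$$
Then $\partial_{xx}U_n=f_nM$. Lemma 4, applied to the test functions used in Lemma 3, gives $\partial_tU_n=g_nj$. So $U_n$ and $C-U_n$ both belong to $\mathcal K$. Define $\tilde U_n$ in the same way from $\tilde H^n$.

These functions lie between $0$ and $C$ and are 1-Lipschitz in $x$. Their time increments are dominated by those of $C$. Hence every subsequence has a further subsequence along which $U_n\to U$ and $\tilde U_n\to\tilde U$ locally uniformly, with $U,\tilde U\in\mathcal K$.

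On $E\cap Q$ we have $u=gj$ and $\tilde u=\tilde gj$. Lemma 6 with $\Lambda_n=M$ gives $p=f\rho$ and $\tilde p=\tilde f\rho$ there.

By bilinearity and Lemma 5(b),
$$0\le D(U_n,\tilde U_n)\le D(C,C).$$
By Lemma 5(a), $D(U_n,\tilde U_n)\to D(U,\tilde U)$ vaguely. Apply Lemma 6 with $\Lambda_n=D(C,C)$, and identify the densities by Lemma 5(c). This gives
$$\rho j\,(f_n\tilde g_n+\tilde f_ng_n)\rightharpoonup\rho j\,(f\tilde g+\tilde fg)\quad\text{on }E\cap Q.$$
Dividing by $\rho j$ proves (14), and with it Theorem 2. ∎

## 7. Proof of Theorem 1

After changing $V$ on a null set, part (a) is the special case of part (b) with $V_R^\pm=V$. We prove (b).

*Step 1: approximation.* For nonnegative $y\in L^1(0,T)$, define
$$J_ny=\min\Big\{n,\ \frac{\lfloor nA_ny\rfloor+1}{n}\Big\},$$
with $A_n$ as in Section 6. The map $J_n$ preserves order. By Jensen's inequality,
$$\|J_ny-A_ny\|_1\le T/n+\|(y-n)^+\|_1.$$
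So $J_ny\to y$ in $L^1$, uniformly on compact sets of nonnegative functions.

The process $V^n=J_nV(\omega,X)$ is simple. Proposition 9 provides causal extensions $\mathbb P_n$ and functions $\lambda_n$ such that $(X,V^n,\lambda_n)$ is calibrated under $\mathbb P_n$.

We check (4). On $\{\|X\|_\infty\le R\}$ we have $J_nV_R^-\le V^n\le J_nV_R^+$. For a.e. $\omega$, the sequence $J_nV_R^+$ converges in $L^1(0,T)$, so it is uniformly integrable in $t$. For a.e. $\omega$, the positive functions $J_nV_R^-$ converge in measure to an a.e. positive function. Hence, almost surely as $N\to\infty$,
$$\sup_n\int_0^T\big(J_nV_R^+\,\mathbf 1_{\{J_nV_R^+>N\}}+\mathbf 1_{\{J_nV_R^-<1/N\}}\big)\,dt\to0.$$
Together with (12), which only uses Lemma 4, this proves (4).

*Step 2: compactness.* By Theorem 2(a), the laws of $X$ under $\mathbb P_n$ are tight. Along a subsequence, $\mathbb P_n$ converges stably to some $\bar{\mathbb P}$. Causality, (C2) and the identity $X_0=\xi$ pass to stable limits.

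The map $X\mapsto V(\omega,X)$ is continuous into $L^1$. So the laws of $V$ under $\mathbb P_n$ converge weakly on $L^1(0,T)$, and are tight. It follows that $\|V^n-V\|_1\to0$ in $\mathbb P_n$-probability, and that the laws of $V^n$ are tight in $L^1$.

By Theorem 2(b), along a further subsequence $\lambda_n\to\lambda$ in $M$-measure, with $\lambda$ finite and Borel. Put $\alpha_t=\lambda(t,X_t)V_t$. The image of $dt\otimes\mathbb P_n$ under $(t,X_t)$ is $M$ for every $n$. Hence $\alpha^n-\alpha\to0$ in $dt\otimes\mathbb P_n$-measure.

*Step 3: convergence of the coefficients.* Let $\Psi_t(\omega,X)$ be bounded, measurable, continuous in $X$, and zero when $|X_t|>R$. We claim that, for $\gamma\in\{\frac12,1\}$,

$$\mathbb E_n\int_0^T\Psi_t\,(\alpha^n_t)^\gamma\,dt\to\bar{\mathbb E}\int_0^T\Psi_t\,\alpha_t^\gamma\,dt. \tag{15}$$

First replace the power by the bounded function $b(s)=(s\wedge N)^\gamma$. By Step 2, we may then replace $\alpha^n$ by $\alpha$.

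By Lusin's theorem, there is a continuous $\hat\lambda\ge0$ with $M(\hat\lambda\ne\lambda)<\varepsilon$. Replacing $\lambda$ by $\hat\lambda$ changes the expectation by at most $\varepsilon N^\gamma\|\Psi\|_\infty$, under every $\mathbb P_n$ and under $\bar{\mathbb P}$. The functional
$$\int_0^T\Psi_t\,b\big(\hat\lambda(t,X_t)V_t\big)\,dt$$
is bounded and continuous in $X$. So stable convergence proves the truncated version of (15).

Taking $\gamma=1$ and $\Psi$ a cutoff function of $X_t$, monotone convergence now gives $\bar{\mathbb E}\int\alpha_t\mathbf 1_{\{|X_t|\le R\}}dt<\infty$ for every $R$. This bound and the uniform integrability in Theorem 2(a) allow us to let $N\to\infty$. That proves (15). Since the paths of $X$ are bounded, we also get $\int_0^T\alpha_t\,dt<\infty$ $\bar{\mathbb P}$-a.s.

*Step 4: identification.* Take $\gamma=1$ and $\Psi_t=\psi(t,X_t)$ in (15), with $\psi$ continuous and compactly supported. The left side equals $\int\psi a\,dM$ for every $n$. This proves (C3).

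For $\phi\in C_c^\infty(\mathbb R^2)$, the process
$$\phi(X_t,W_t)-\int_0^t\Big(\tfrac12\alpha^n_r\,\phi_{xx}+\sqrt{\alpha^n_r}\,\phi_{xw}+\tfrac12\phi_{ww}\Big)(X_r,W_r)\,dr$$
is a $\mathbb P_n$-martingale. Test its increment over $[s,s']$ against bounded $\bar{\mathcal F}_s$-measurable variables that are continuous in $X$. By stable convergence and (15), the same process with $\alpha$ in place of $\alpha^n$ is a $\bar{\mathbb P}$-martingale.

Thus, under $\bar{\mathbb P}$, the pair $(X,W)$ is a continuous local martingale with
$$d\langle X\rangle=\alpha\,dt,\qquad d\langle X,W\rangle=\sqrt\alpha\,dt,\qquad d\langle W\rangle=dt.$$
The local martingale $X-\xi-\int_0^\cdot\sqrt\alpha\,dW$ has zero bracket, so it vanishes. This is (C1). Lemma 4 shows that $X$ is a true martingale. ∎

## 8. Limits of the theorem

**Positivity cannot be dropped.** Suppose $\mu_0$ is a Dirac mass and $V$ vanishes on $[0,\varepsilon]$ with positive probability. Then $X_\varepsilon$ has an atom for every choice of $\lambda$. So even the Black–Scholes surface cannot be matched.

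**The extension cannot be avoided.** Barlow [2] constructed a continuous $\sigma$, bounded between positive constants, for which $dX=\sigma(X)\,dW$ has no strong solution. Take $V\equiv1$ and the Dupire flow of its weak solution. Then (C3) forces $\lambda=\sigma^2$ $M$-a.e., so no calibrated $X$ is adapted to $W$.

**The leverage function need not be unique.** Let $T=\frac12$, $a=\mathbf 1_{\{x\ne0\}}$ and
$$\mu_t=(1-t)\delta_0+\int_0^t\mathcal N(0,s)\,ds.$$
Let $V$ be constant in time, $\mathcal F_0$-measurable and uniform on $\{1,2\}$. Let $\zeta$ be an independent uniform variable on $(0,\frac12)$. For either $v\in\{1,2\}$, set
$$X_t=\mathbf 1_{\{V=v\}}(W_t-W_{t\wedge\zeta}),\qquad\lambda=v^{-1}\mathbf 1_{\{x\ne0\}}.$$
In both cases $\alpha_t=\mathbf 1_{\{X_t\neq0\}}$, $dX=\sqrt\alpha\,dW$, and $X_t$ has law $\mu_t$. These are two calibrated models with the same data and different leverage functions.
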